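# A Constant-Factor Parameterized Approximation for Directed Multicut

Claude

*Autonomous unpublished manuscript*

**Abstract.** Directed Multicut asks for $k$ arcs whose removal destroys all paths between given ordered pairs of vertices. It is W[1]-hard even for four pairs, and to our knowledge the best ratio attainable in time $f(k)\,n^{O(1)}$ was $O(k)$. We give a deterministic $4$-approximation with such a running time. If the number of pairs is also a parameter, the ratio improves to $2$. The method also gives a constant ratio for a common generalization of Directed Multicut and $q$-Hitting Set.

The algorithms solve a linear relaxation repeatedly. After each round they mark a bounded number of vertices, guess which of these stay connected when an optimal solution is removed, and add the guess to the relaxation. Our main technical theorem shows that a long sequence of such fractional solutions can be rounded with constant loss, unless it exposes an arc of the optimum. The relaxation itself has unbounded integrality gap.

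## 1 Introduction

This paper studies how far parameterized approximation reaches among deletion problems whose obstacles have unbounded size. Let $G=(V,E)$ be a digraph, $D\subseteq E$ a set of *deletable* arcs, and $\mathcal T\subseteq V\times V$ a set of *terminal pairs*. A *multicut* is a set $S\subseteq D$ such that $G-S$ has no path from $s$ to $t$ for any $(s,t)\in\mathcal T$. *Directed Multicut* asks for a multicut of size at most $k$. The vertex deletion version reduces to this one by splitting each vertex into a deletable arc, and Vertex Cover is a special case.

For Vertex Cover and $3$-Hitting Set, Kulik and Shachnai [KS20] obtained fast parameterized approximations by randomized branching, and pointed to other deletion problems as a further direction. Their algorithms branch on a bounded set of elements that must meet the optimum. In Directed Multicut the obstacles are arbitrarily long paths, and no such set can be found efficiently unless FPT = W[1].

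A natural attack runs as follows. Compute a fractional multicut, and round it crudely to a set $N$ of $k^{O(1)}$ arcs. If $N$ meets an optimal solution $S$, branch on a common arc. Otherwise, guess which endpoints of $N$ reach one another in $G-S$, add this information to the linear program, and repeat. The process need not find an arc of $S$ within $f(k)$ rounds. We show that when it does not, the fractional solutions it has produced determine a good multicut.

### 1.1 Our Results

#### 1.1.1 Directed Multicut

An *$\alpha$-approximation* is an algorithm that returns a solution of size at most $\alpha k$ whenever one of size at most $k$ exists, and otherwise returns such a solution or fails. We write $n$ for the input size and $p=|\mathcal T|$. All our algorithms are deterministic.

**Theorem 1.** *Directed Multicut has a $4$-approximation with running time $2^{2^{\mathrm{poly}(k)}}n^{O(1)}$.*

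**Theorem 2.** *Directed Multicut has a $2$-approximation with running time $2^{2^{\mathrm{poly}(k+p)}}n^{O(1)}$.*

The table compares these ratios with the best ones known to us in fixed-parameter time.

| Parameter | Previous ratio | This paper |
|---|---|---|
| $k$ | $O(k)$ [Gup03] | $4$ |
| $k+p$ | $\min\{O(k),\lceil p/3\rceil\}$ [Gup03, CF19, HJL+23] | $2$ |

Theorem 1 extends to disjunctive constraints. In *$q$-Disjunctive Directed Multicut* the input has a family of *requests*, each a set of at most $q$ ordered pairs. A solution is a subset of $D$ whose removal disconnects at least one pair of every request. The case $q=1$ is Directed Multicut. If $G$ is a matching and the pairs are its arcs, the problem is $q$-Hitting Set.

**Theorem 3.** *$q$-Disjunctive Directed Multicut has a $(2q^2+2)$-approximation with running time $2^{2^{\mathrm{poly}(k+q)}}n^{O(1)}$.*

#### 1.1.2 Rounding Sequences of Layers

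The three algorithms rest on one rounding theorem. Fix an instance with $k,q\ge1$, and put
$$\varepsilon=\frac1{30q^2k^2},\qquad \nu=\frac{60k^3}{\varepsilon^3}.$$
For a set of arcs $N$, let $V(N)$ be the set of their endpoints. All paths are simple, and $P[u,v]$ is the subpath of $P$ from $u$ to $v$.

**Definition 4.** A *layer* is a triple $(x,d,N)$ with the following properties.

- **(L1)** The function $x:E\to\mathbb R_{\ge0}$ vanishes outside $D$, and $x(E)\le k$.
- **(L2)** The function $d:V\times V\to[0,1]$ satisfies $d(u,u)=0$ and the triangle inequality. Every arc $e=(u,v)$ has $d(u,v)\le x(e)$, and every request $R$ has $\sum_{(s,t)\in R}d(s,t)\ge1$.
- **(L3)** $N\subseteq D$, $|N|\le\nu$, and $d(u,v)<\varepsilon$ whenever $G-N$ has a path from $u$ to $v$.

Let $S$ be a solution with $|S|\le k$. We write $u\leadsto v$ if $G-S$ has a path from $u$ to $v$. This relation is reflexive and transitive.

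**Definition 5.** Let $W_1\subseteq V$, let $(x_r,d_r,N_r)$ be a layer for each *round* $r=1,\dots,M$, and put $W_{r+1}=W_r\cup V(N_r)$. The sequence *follows* $S$ if, for all $r$ and all $a,b\in W_r$, we have $d_r(a,b)=0$ when $a\leadsto b$ and $d_r(a,b)=1$ otherwise. It *misses* $S$ if $S\cap N_r=\emptyset$ for all $r$.

**Definition 6.** A *frame* consists of rounds $r_1<\dots<r_h$ and a set $B\subseteq W_{r_1}$ with $|B|\le h$. For $1\le j\le h$ define
$$m_j^+(r)=\sum_{\substack{e=(u,v)\in E\\ |\{w\in B:\ w\leadsto u\}|=j}}x_r(e),\qquad m_j^-(r)=\sum_{\substack{e=(u,v)\in E\\ |\{w\in B:\ v\leadsto w\}|=j}}x_r(e).$$
The frame is *balanced* if each of these $2h$ quantities varies by at most $\varepsilon/h$ over $r\in\{r_1,\dots,r_h\}$. Put $U=B\cup V(N_{r_1})\cup\dots\cup V(N_{r_h})$. A path is *monotone on* a vertex set $Y$ if $a\leadsto b$ whenever $a,b\in Y$ occur on it in this order.

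For vertex sets $A,A',X$, let $\mathrm{cut}(A,A',X)$ be a smallest subset of $D$ that meets every path from $A$ to $A'$ in $G-X$, if there is one. Ties are broken by any fixed maximum flow algorithm. We call this a *basic cut over $W$* if $A,A',X\subseteq W$. There are at most $8^{|W|}$ basic cuts over $W$, and they can be listed without knowing $S$.

**Theorem 7.** *Consider a balanced frame in a sequence that follows and misses $S$. There are numbers $\theta^+,\theta^->0$ with $\theta^++\theta^-=1/q-6\varepsilon$, and a union $F$ of basic cuts over $U$ with $|F|\le2qk$, such that the following holds. Let $Q$ be a path from $u$ to $v$ in $G-F$ that is monotone on $U$.*

1. *If $u\in B$, then $d_{r_j}(u,v)<\theta^++\varepsilon$ for some $j$.*
2. *If $v\in B$, then $d_{r_j}(u,v)<\theta^-+\varepsilon$ for some $j$.*

### 1.2 Layers, Types and Ranks

We describe the argument informally, for $q=1$. A fractional multicut can be rounded by cutting a ball around each source. This may charge one arc once for every source, and so loses a factor $p$. We need a way to share the cuts.

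**Types.** The *type* of a vertex is the set of vertices of $B$ that reach it in $G-S$. Types only grow along paths of $G-S$, so such a path between two vertices of equal type stays within that type. This suggests one minimum cut per type, paid for by the fractional mass on that type. Each arc is then charged once. The algorithm need not know the types of all vertices, because the cuts are specified by marked vertices alone.

**Ranks.** A path may collect its fractional length in many types, and so avoid all of these cuts. To prevent this we use different layers for different types: a type of size $j$ is cut according to layer $r_j$. Consider the last vertex of a path that was marked before layer $r_j$. As $j$ grows this vertex moves forward, and the size of its type does not decrease. A discrete fixed point argument gives an index $j$ such that the path stays in a single type of size $j$ while it crosses layer $r_j$. Balance ensures that the pieces taken from different layers have total mass about $k$.

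**Both directions.** A path that survives these cuts is short from its start to its first arc of $S$. Cuts in the reverse direction make it short after its last arc of $S$, and account for the factor $2$. These bounds hold in different layers, but the pigeonhole principle lets us use only layers that nearly agree on the relevant distances. With unboundedly many pairs we apply the rounding twice, which gives the factor $4$.

### 1.3 Related Work

Undirected Multicut is fixed-parameter tractable in $k$ [MR14, BDT18], whereas Directed Multicut is W[1]-hard [MR14]. The directed problem is fixed-parameter tractable for two pairs [CHM13] and for three [HJL+23], and W[1]-hard for four [PW18].

In polynomial time, Gupta [Gup03] finds a multicut of size $O(k^2)$. The flow-cut gap approaches $p$ [SSZ04], and approximation within $2^{\Omega(\log^{1-\delta}n)}$ is hard for every $\delta>0$ unless NP $\subseteq$ ZPP [CK09].

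The closest earlier work is that of Chitnis and Feldmann [CF19]. They obtain the ratio $\lceil p/2\rceil$ in fixed-parameter time by solving two pairs at a time, and rule out ratios below $59/58$ under Gap-ETH. With [HJL+23], their grouping gives $\lceil p/3\rceil$. See [FKLM20] for a survey. Parameterized $2$-approximations are known for Directed Odd Cycle Transversal [LRSZ20], for several feedback set problems [LMRSZ21], and for Symmetric Directed Multicut [ERW22]. Disjunctive requests were studied in undirected graphs in [OW23].

Randomized branching [KS20] trades accuracy for speed on problems that are already fixed-parameter tractable. Recent manuscripts claim to refute the Exponential Time Hypothesis, which would give exact $2^{o(k)}n^{O(1)}$-time algorithms for Vertex Cover and $q$-Hitting Set [KPS+26]. For Directed Multicut, what is at stake is fixed-parameter tractability itself. Our results do not depend on those claims.

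Several of our ingredients have precedents. Lemma 8 is a weak form of Gupta's rounding [Gup03]. Cutting balls at a random radius is standard; see [CM16] for directed multiway cut. Adding connections consistent with an unknown solution is the idea behind flow augmentation [KKPW22]. Paying a factor $2$ for cuts from two sides is the theme of [LMRSZ21]. We use none of these results as a black box.

### 1.4 Organization

Section 2 constructs sequences of layers. Section 3 proves Theorem 2, and Section 4 proves Theorems 1 and 3. Section 5 gives the proof of Theorem 7 and can be read independently of Sections 2–4. Section 6 lists open problems.

## 2 Our Technique: Warm-up

Conditions (L1) and (L2) form a linear program of polynomial size. Any solution of it extends to a layer.

**Lemma 8.** *Given $x$ and $d$ satisfying (L1) and (L2), a set $N$ satisfying (L3) can be computed in polynomial time.*

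*Proof.* Start with the arcs having $x(e)\ge\varepsilon/12$. There are at most $12k/\varepsilon$ of them. Repeat the following step while $G-N$ has a path $P$ from some $u$ to some $v$ with $d(u,v)\ge\varepsilon$.

We have $x(P)\ge\varepsilon$. Let $P_1$ be the longest prefix of $P$, and $P_2$ the longest suffix, of $x$-length at most $\varepsilon/3$. Every arc of $P$ has length less than $\varepsilon/12$, so $x(P_1),x(P_2)>\varepsilon/4$. The vertices $z$ of $P_1$ satisfy $d(u,z)\le\varepsilon/3$, and those of $P_2$ satisfy $d(u,z)\ge2\varepsilon/3$.

Hence, for $\theta\in[\varepsilon/3,2\varepsilon/3)$, the ball $\Gamma_\theta=\{z:d(u,z)\le\theta\}$ contains $P_1$ and is disjoint from $P_2$. An arc $e$ leaves $\Gamma_\theta$ for a set of radii of measure at most $x(e)$. So some such ball is left by at most $3k/\varepsilon$ arcs, all with positive $x$-value and therefore deletable. Add them to $N$.

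To count the steps, let $\Phi=\sum x(e)x(f)$, where the sum is over ordered pairs of arcs such that $G-N$ has a path from the head of $e$ to the tail of $f$. Initially $\Phi\le k^2$. A step adds no terms, and removes all terms with $e\in P_1$ and $f\in P_2$. It thus decreases $\Phi$ by at least $\varepsilon^2/16$. At the end,
$$|N|\le\frac{12k}{\varepsilon}+\frac{16k^2}{\varepsilon^2}\cdot\frac{3k}{\varepsilon}\le\nu.\qquad\blacksquare$$

Since $q\varepsilon<1$, the set $N$ is itself a solution, of size polynomial in $k$ and $q$. To obtain a constant ratio we need many layers.

### 2.1 Generating Sequences

Given an initial set $W_1$, put
$$h=8q^2\nu+|W_1|,\qquad K=(hk/\varepsilon)^{4h^2},\qquad L=(h+2q+1)K^{2q+1},\qquad M=qL+1.$$

**Algorithm 1 (Layers).** For $r=1,\dots,M$:

1. Branch over all functions $\delta:W_r\times W_r\to\{0,1\}$.
2. Find $(x_r,d_r)$ satisfying (L1), (L2) and $d_r(a,b)=\delta(a,b)$ for all $a,b\in W_r$. Abandon the branch if there is none.
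3. Compute $N_r$ by Lemma 8, and set $W_{r+1}=W_r\cup V(N_r)$.

Output the sequences of all completed branches.

**Lemma 9.** *Algorithm 1 outputs at most $2^{h^2M^3}$ sequences, in time $2^{O(h^2M^3)}n^{O(1)}$. For every solution $S$ with $|S|\le k$, one of them follows $S$.*

*Proof.* We have $|W_r|\le hM$ for all $r\le M+1$, which gives the bounds. Consider the branch that always chooses $\delta(a,b)=0$ exactly when $a\leadsto b$. Its linear programs are feasible: take $x$ to be the indicator of $S$, and put $d(u,v)=0$ if $u\leadsto v$ and $d(u,v)=1$ otherwise. ∎

### 2.2 Thinning a Sequence

The analysis keeps only rounds that resemble one another.

**Lemma 10.** *Suppose that each round in a set $I$ is assigned a vector in $[0,1]^m$, where $m\le4h^2$. Then there is $I'\subseteq I$ with $|I'|\ge|I|/K$ on which each coordinate varies by at most $\varepsilon/(hk)$.*

*Proof.* Divide $[0,1]^m$ into at most $K$ cubes of side $\varepsilon/(hk)$, and take the most popular cube. ∎

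We call this *thinning* $I$ with respect to the coordinates. A thinned distance varies by at most $\varepsilon$. Thinning with respect to the numbers $m_j^\pm(r)/k$ gives the balance required in Definition 6. Thinning is used only in the analysis, so the coordinates may depend on $S$.

## 3 Application to Few Terminal Pairs

In this section $q=1$, and $W_1$ is the set of endpoints of the pairs in $\mathcal T$.

**Algorithm 2 (FewPairs$(G,\mathcal T,k)$).**

1. If $\emptyset$ is a multicut, return it. Otherwise, if $k=0$, fail.
2. For each sequence output by Algorithm 1:
   - (a) For each $e\in N_1\cup\dots\cup N_M$, call FewPairs$(G-e,\mathcal T,k-1)$. If it returns $F'$, return $F'\cup\{e\}$.
   - (b) Let $Z$ be the union of the basic cuts over $W_{M+1}$ of size at most $2k$.
   - (c) If some $F\subseteq Z$ with $|F|\le2k$ is a multicut, return it.
3. Fail.

**Lemma 11.** *If a sequence follows and misses $S$, then its set $Z$ contains a multicut of size at most $2k$.*

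*Proof.* Write $u_e$ and $v_e$ for the tail and head of an arc $e$. Thin $\{1,\dots,M\}$ with respect to the distances $d_r(u_e,v_f)$ for $e,f\in S$. At least $(h+1)K$ rounds remain. Let $b$ be the first of them, and put $B=W_1\cup V(N_b)$. Then $|B|\le h$.

Thin the other remaining rounds with respect to the numbers $m_j^\pm(r)/k$ and the distances $d_r(w,u_e)$ and $d_r(v_e,w)$, for $w\in B$ and $e\in S$. These are at most $2h+2hk\le4h^2$ coordinates, so at least $h$ rounds survive. Any $h$ of them form a balanced frame with $B$. Let $F$ and $\theta^\pm$ be given by Theorem 7. Then $F\subseteq Z$ and $|F|\le2k$.

Suppose that $G-F$ has a path from $s$ to $t$ for some $(s,t)\in\mathcal T$. Both ends lie in $B$. Split the path at its vertices in $B$. Since $s\not\leadsto t$, some piece $P$, from $w$ to $w'$, has $w\not\leadsto w'$. Thus $P$ contains an arc of $S$. Let $e$ be the first such arc and $f$ the last.

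The piece $P$ contains no arc of $N_b$. Such an arc has both ends in $B$, so it would be all of $P$, and $S\cap N_b=\emptyset$. By (L3), $d_b(u_e,v_f)<\varepsilon$. By the first thinning, every round $r$ of the frame satisfies
$$d_r(u_e,v_f)<2\varepsilon.$$

The paths $P[w,u_e]$ and $P[v_f,w']$ lie in $G-S$, so they are monotone on $U$. Theorem 7 bounds the distance between the ends of each of them in some round of the frame. By the second thinning, every round $r$ of the frame satisfies
$$d_r(w,u_e)<\theta^++2\varepsilon,\qquad d_r(v_f,w')<\theta^-+2\varepsilon.$$

Adding the three bounds gives $d_r(w,w')<1$. But $w,w'\in W_r$ and $w\not\leadsto w'$, so $d_r(w,w')=1$. This contradiction shows that $F$ is a multicut. ∎

*Proof of Theorem 2.* We use induction on $k$; the case $k=0$ is Step 1. Every returned set is a multicut of size at most $2k$. Suppose that a multicut $S$ with $|S|\le k$ exists, and take a sequence that follows it (Lemma 9). If some $N_r$ contains an arc $e\in S$, then $S\setminus\{e\}$ is a multicut of $G-e$, and Step 2(a) succeeds by induction. Otherwise Step 2(c) succeeds by Lemma 11.

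We have $h=\mathrm{poly}(k+p)$ and $M=2^{\mathrm{poly}(k+p)}$. The numbers of sequences, basic cuts, subsets of $Z$ examined and recursive calls made by one call are all $2^{2^{\mathrm{poly}(k+p)}}$. The recursion has depth at most $k$, which gives the running time. ∎

## 4 Advanced Rounding for Arbitrarily Many Requests

We now allow any $q$ and any number of requests, and take $W_1=\emptyset$. The terminals are too numerous for their connections to be guessed. Instead, we use Algorithm 2 to make all surviving paths monotone, and use Theorem 7 to make them short in most of a few selected rounds.

**Algorithm 3 (ManyRequests$(G,k)$).**

1. If $\emptyset$ is a solution, return it. Otherwise, if $k=0$, fail.
2. For each sequence output by Algorithm 1:
   - (a) For each $e\in N_1\cup\dots\cup N_M$, call ManyRequests$(G-e,k-1)$ with the same requests. If it returns $F'$, return $F'\cup\{e\}$.
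   - (b) Let $Z$ be the union of the basic cuts over $W_{M+1}$ of size at most $2qk$.
   - (c) For each set $\mathcal T'$ of at most $h^6$ ordered pairs of vertices of $W_{M+1}$, call FewPairs$(G,\mathcal T',k)$ and add its output, if any, to $Z$.
   - (d) If some $F\subseteq Z$ with $|F|\le(2q^2+2)k$ is a solution, return it.
3. Fail.

The analysis uses two lemmas, proved in Section 4.1. Both concern a sequence that follows and misses $S$.

**Lemma 12.** *Let $J$ be a set of $L$ rounds. Let $B$ satisfy $|B|\le h$ and $B\subseteq W_r$ for all $r\in J$. Then there are a set $C\subseteq J$ of $2q+1$ rounds, a set $Y\subseteq W_{M+1}$ with $|Y|\le h^2$, and a union $F$ of basic cuts over $W_{M+1}$ with $|F|\le2qk$, such that the following holds. If a path from $s$ to $t$ in $G-F$ meets $B$ and is monotone on $Y$, then $d_c(s,t)<1/q$ for all but at most two $c\in C$.*

**Lemma 13.** *The set $Z$ in Step 2(d) contains a solution of size at most $(2q^2+2)k$.*

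*Proof of Theorems 1 and 3.* Correctness follows by induction on $k$ as for Theorem 2, with Lemma 13 in place of Lemma 11. Here $h=\mathrm{poly}(k+q)$. Step 2(c) makes $2^{\mathrm{poly}(k+q)}$ calls, each with at most $h^6$ pairs. The other steps are counted as before, so the running time is $2^{2^{\mathrm{poly}(k+q)}}n^{O(1)}$. Theorem 1 is the case $q=1$. ∎

### 4.1 Proofs

*Proof of Lemma 12.* Starting from $J$, repeat the following $2q+1$ times. Move the last remaining round $c$ into $C$. Then thin the other remaining rounds with respect to the numbers $m_j^\pm(r)/k$ and the distances $d_r(w,z)$ and $d_r(z,w)$, for $w\in B$ and $z\in V(N_c)$. These are at most $2h+4\nu h\le4h^2$ coordinates.

One repetition turns at least $aK^i$ rounds into at least $(a-1)K^{i-1}$. So at least $h$ rounds remain at the end, and $h$ of them form a balanced frame with $B$. The construction ensures the following.

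> $(\ast)$ For $c_0\in C$, $w\in B$ and $z\in V(N_{c_0})$, each of $d_r(w,z)$ and $d_r(z,w)$ varies by at most $\varepsilon$ as $r$ ranges over the frame and the rounds of $C$ that precede $c_0$.

Let $F$ and $\theta^\pm$ be given by Theorem 7. Put $B'=B\cup\bigcup_{c\in C}V(N_c)$ and $Y=U\cup B'$. Then $|Y|\le h+2\nu(h+2q+1)\le h^2$.

Let $P$ be a path as in the statement, and let $w\in B$ be a vertex of $P$. We claim that
$$d_c(w,t)<\theta^++3\varepsilon\quad\text{for all but at most one }c\in C.\tag{1}$$
Let $z$ be the last vertex of $P[w,t]$ in $B'$. For every $c\in C$, the path $P[z,t]$ has no arc of $N_c$, so $d_c(z,t)<\varepsilon$. Monotonicity gives $w\leadsto z$. If $z\in B$, then $d_c(w,z)=0$ for all $c\in C$, and (1) follows. Otherwise $z\in V(N_{c_0})$ for some $c_0\in C$, and we consider the rounds $c\ne c_0$ of $C$.

- If $c>c_0$, then $w,z\in W_c$, so $d_c(w,z)=0$.
- If $c<c_0$, apply Theorem 7 to $P[w,z]$. It gives $d_r(w,z)<\theta^++\varepsilon$ for some round $r$ of the frame. By $(\ast)$, $d_c(w,z)<\theta^++2\varepsilon$.

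This proves (1). The same argument, applied to the first vertex of $P[s,w]$ in $B'$, gives $d_c(s,w)<\theta^-+3\varepsilon$ for all but at most one $c\in C$. Outside the two exceptional rounds,
$$d_c(s,t)<\theta^++\theta^-+6\varepsilon=1/q.\qquad\blacksquare$$

*Proof of Lemma 13.* Divide the rounds $2,\dots,M$ into consecutive blocks $J_1,\dots,J_q$ of $L$ rounds each. Put $B_1=V(N_1)$. For $g=1,\dots,q$, apply Lemma 12 to $J_g$ and $B_g$ to obtain $C_g$, $Y_g$ and $F_g$, and set
$$B_{g+1}=B_g\cup\bigcup_{c\in C_g}V(N_c).$$
The lemma applies because $B_g$ consists of vertices marked before $J_g$, and $|B_g|\le2\nu(1+q(2q+1))\le h$.

Let $Y=Y_1\cup\dots\cup Y_q$, so that $|Y|\le h^3$, and let
$$\mathcal T'=\{(a,b)\in Y\times Y:\ a\not\leadsto b\}.$$
The set $S$ is a multicut for $\mathcal T'$. By Theorem 2, Step 2(c) adds to $Z$ a multicut $F_0$ for $\mathcal T'$ with $|F_0|\le2k$. Every path in $G-F_0$ is monotone on $Y$. The set $F=F_0\cup F_1\cup\dots\cup F_q$ lies in $Z$ and has size at most $(2q^2+2)k$.

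Suppose that $F$ violates a request $R$, and choose a path in $G-F$ for each pair of $R$. If all these paths avoided $N_1$, then $\sum_{(s,t)\in R}d_1(s,t)<q\varepsilon<1$, contrary to (L2). So one of them meets $B_1$.

Call a path *bad for $g$* if it avoids $B_g$ and meets $B_{g+1}$. The sets $B_g$ are nested, so each path is bad for at most one $g$. A path that meets $B_1$ is bad for none. Hence there is $g\in\{1,\dots,q\}$ for which no chosen path is bad.

Consider a chosen path from $s$ to $t$. If it avoids $B_{g+1}$, then $d_c(s,t)<\varepsilon<1/q$ for all $c\in C_g$. Otherwise it meets $B_g$, and Lemma 12 gives $d_c(s,t)<1/q$ with at most two exceptions. There are at most $q$ paths and $|C_g|=2q+1$, so some $c\in C_g$ is exceptional for none of them. Then $\sum_{(s,t)\in R}d_c(s,t)<1$, contrary to (L2). ∎

## 5 The Analysis of the Rounding

This section proves Theorem 7. Fix a balanced frame in a sequence that follows and misses $S$. We construct the cuts for part 1 of the theorem. Those for part 2 are obtained by reversing all arcs.

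The *type* of a vertex $u$ is
$$\tau(u)=\{w\in B:\ w\leadsto u\},$$
and its *rank* is $|\tau(u)|$. If $u\leadsto v$, then $\tau(u)\subseteq\tau(v)$. Put $U_1=B$ and $U_{j+1}=U_j\cup V(N_{r_j})$ for $1\le j\le h$. Then $U_j\subseteq W_{r_j}$ and $U_{h+1}=U$.

For a nonempty $\sigma\subseteq B$ with $|\sigma|=j$, and for $\theta\ge k\varepsilon$, define
$$\begin{aligned}
A_\sigma&=\{a\in U_j:\ \tau(a)=\sigma\},\\
A'_\sigma(\theta)&=\{z\in U_{j+1}:\ \tau(z)=\sigma,\text{ and } d_{r_j}(w,z)>\theta\text{ for some }w\in\sigma\},\\
X_\sigma&=\{z\in U_{j+1}:\ \tau(z)\ne\sigma\},\\
F_\sigma(\theta)&=\mathrm{cut}\bigl(A_\sigma,A'_\sigma(\theta),X_\sigma\bigr).
\end{aligned}$$
Let $F^+(\theta)=\bigcup_\sigma F_\sigma(\theta)$. The theorem follows from two lemmas. The first bounds the size of these cuts, and the second shows that they leave only short paths.

**Lemma 14.** *The cuts $F_\sigma(\theta)$ exist for all $\theta\ge k\varepsilon$, and $\int_{k\varepsilon}^1|F^+(\theta)|\,d\theta\le k+\varepsilon$.*

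**Lemma 15.** *Let $Q$ be a path in $G-F^+(\theta)$ from $w\in B$ to $v$ that is monotone on $U$. Then $d_{r_j}(w,v)<\theta+\varepsilon$ for some $j$.*

### 5.1 The Size of the Cuts

*Proof of Lemma 14.* Fix $\sigma$, let $j=|\sigma|$, and write $(x,d,N)$ for the layer of round $r_j$. Put $y_\sigma(e)=x(e)$ if the tail of $e$ has type $\sigma$, and $y_\sigma(e)=0$ otherwise. Let $\ell(z)$ be the $y_\sigma$-distance from $A_\sigma$ to $z$ in $G-X_\sigma$, which may be infinite. We claim that
$$d(w,z)\le\ell(z)+k\varepsilon\qquad\text{for all }w\in\sigma\text{ and }z\in U_{j+1}\setminus X_\sigma.\tag{2}$$

We may assume that $\ell(z)$ is finite. Take a path in $G-X_\sigma$ of $y_\sigma$-length $\ell(z)$ from some $a\in A_\sigma$ to $z$. Since $w,a\in W_{r_j}$ and $w\leadsto a$, we have $d(w,a)=0$. Split the path at its vertices in $U_{j+1}$. All of these have type $\sigma$. There are two kinds of pieces.

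- A piece with no arc of $S$ is a path of $G-S$ between two vertices of type $\sigma$. All its vertices therefore have type $\sigma$, and its $x$-length equals its $y_\sigma$-length. By (L2), this length bounds the $d$-distance between its ends.
- A piece with an arc of $S$ has no arc of $N$. Indeed, an arc of $N$ has both ends in $U_{j+1}$, so it would be the whole piece, and $S\cap N=\emptyset$. By (L3), the $d$-distance between the ends of the piece is less than $\varepsilon$.

At most $k$ pieces are of the second kind, so the triangle inequality gives (2).

By (2), every $z\in A'_\sigma(\theta)$ has $\ell(z)>\theta-k\varepsilon\ge0$, whereas $\ell=0$ on $A_\sigma$. So the arcs $(z,z')$ of $G-X_\sigma$ with
$$\ell(z)\le\theta-k\varepsilon<\ell(z')$$
meet every path from $A_\sigma$ to $A'_\sigma(\theta)$ in $G-X_\sigma$. They have positive $y_\sigma$-value and are therefore deletable. Thus $F_\sigma(\theta)$ exists, and is no larger than this set of arcs.

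An arc $e$ belongs to this set for a set of values $\theta$ of measure at most $y_\sigma(e)$. Hence $\int_{k\varepsilon}^1|F_\sigma(\theta)|\,d\theta\le y_\sigma(E)$. Summing over $\sigma$ and using balance,
$$\int_{k\varepsilon}^1|F^+(\theta)|\,d\theta\le\sum_{j=1}^h m_j^+(r_j)\le\sum_{j=1}^h\Bigl(m_j^+(r_1)+\frac\varepsilon h\Bigr)\le k+\varepsilon.\qquad\blacksquare$$

### 5.2 The Surviving Paths

*Proof of Lemma 15.* For $1\le j\le h+1$, let $a_j$ be the last vertex of $Q$ in $U_j$. It exists because $w\in U_1$. The vertices $w,a_1,\dots,a_{h+1}$ occur on $Q$ in this order, possibly with coincidences. Let $\rho_j$ be the rank of $a_j$. Monotonicity gives
$$w\in\tau(a_1)\subseteq\dots\subseteq\tau(a_{h+1}),\qquad 1\le\rho_1\le\dots\le\rho_{h+1}\le h.$$

Let $j$ be the least index in $\{1,\dots,h\}$ with $\rho_{j+1}\le j$. Such an index exists since $\rho_{h+1}\le h$. We have $\rho_j\ge j$: for $j=1$ this is immediate, and for $j>1$ it follows from minimality. Therefore $\rho_j=\rho_{j+1}=j$. So $a_j$ and $a_{j+1}$ have the same type $\sigma$, with $|\sigma|=j$ and $w\in\sigma$.

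By monotonicity, all vertices of $U$ on $Q[a_j,a_{j+1}]$ have type $\sigma$. This subpath thus lies in $G-X_\sigma$. It starts in $A_\sigma$ and avoids $F_\sigma(\theta)$, so $a_{j+1}\notin A'_\sigma(\theta)$. Hence
$$d_{r_j}(w,a_{j+1})\le\theta.$$

No vertex of $V(N_{r_j})$ follows $a_{j+1}$ on $Q$, so $Q[a_{j+1},v]$ has no arc of $N_{r_j}$. By (L3), $d_{r_j}(a_{j+1},v)<\varepsilon$. The triangle inequality completes the proof. ∎

### 5.3 Choosing the Radii

*Proof of Theorem 7.* Reverse all arcs and pairs, and exchange the two arguments of every $d_r$. The sequence still follows and misses $S$, and $m_j^+$ is exchanged with $m_j^-$. Lemmas 14 and 15 use only that each $F_\sigma(\theta)$ is a minimum cut. They therefore also give unions $F^-(\theta)$ of basic cuts over $U$, with the same integral bound, such that Lemma 15 holds for paths that end in $B$.

Choose $\theta^+$ uniformly from $[k\varepsilon,\ 1/q-(k+6)\varepsilon]$, and put $\theta^-=1/q-6\varepsilon-\theta^+$. Then $\theta^-$ is uniform on the same interval. By Lemma 14,
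$$\mathbb E\bigl[|F^+(\theta^+)|+|F^-(\theta^-)|\bigr]\le\frac{2(k+\varepsilon)}{1/q-(2k+6)\varepsilon}<2qk+1.$$
The last inequality is equivalent to $q\varepsilon\bigl(2+(2qk+1)(2k+6)\bigr)<1$. It holds because the expression in parentheses is at most $26qk^2$.

Sizes are integers, so for some choice of the radii the set $F=F^+(\theta^+)\cup F^-(\theta^-)$ has at most $2qk$ arcs. Lemma 15 and its reverse give parts 1 and 2. ∎

## 6 Discussion

Directed Multicut has a constant-factor approximation in fixed-parameter time, although it is W[1]-hard and its natural relaxation has unbounded gap. Several questions remain.

- **The optimal ratio.** We do not know whether $2$ and $4$ are best possible. The lower bound of [CF19] is much smaller, and its hypothesis, Gap-ETH, would fall with ETH. A lower bound that assumes only FPT $\ne$ W[1] would be of interest.
- **The running time.** The double exponential comes from guessing connections among the vertices of exponentially many layers, of which the analysis keeps only $\mathrm{poly}(k)$. Generating similar layers directly could give time $2^{\mathrm{poly}(k)}n^{O(1)}$. One could then ask for a trade-off between ratio and running time, as in [KS20].
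- **Disjunctive requests.** Theorem 3 loses one factor $q$ in the radii and another in the number of blocks. We do not know whether the ratio $O(q)$ is attainable.
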